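\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{coro}{Corollary}
\newtheorem*{quoted}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Bm}{\mathbb B^m}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ca}{{\rm can}}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\SU}{{\rm SU}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}

\begin{document}

\title[The Milnor-Wood inequality on every curve]{The Milnor-Wood inequality\\ on every curve of a variety of general type}
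\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_\rho$ be the Toledo class of a representation of the fundamental group of a variety of general type in a simple Lie group of Hermitian type of rank $r$. We prove that the classes $\frac r2K\pm L_\rho$ are nef on the canonical model, and ample unless its universal cover splits off a disc. This is a Milnor-Wood inequality valid for all curves and all polarizations, whose constant is optimal for every group and every dimension. On ball quotients of dimension $m$ the constant improves to $\frac r{m+1}$. We deduce sharp bounds for the powers of $L_\rho$, and we show that a representation which is maximal along a single nondegenerate curve is maximal.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected simple noncompact Lie group of Hermitian type with finite center, $\Y$ is its symmetric space and $r$ is the rank of $\Y$. We scale the invariant K\"ahler form $\omega_\Y$ so that the holomorphic sectional curvatures fill the interval $[-1,-1/r]$. A representation $\rho:\pi_1(X)\to G$ has a \emph{Toledo class}
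$$
L_\rho=\frac1{4\pi}f^\star[\omega_\Y]=\frac1{c_\Y}\,c_1(f^\star K_\Y)\in H^2(X,\Q),
$$
where $f:\widetilde X\to\Y$ is a continuous $\rho$-equivariant map and $c_\Y$ is the genus of $\Y$.

If $X$ is a curve of genus $g\geq2$, the classical Milnor-Wood inequality \cite{DT,CO} reads $|\deg L_\rho|\leq\frac r2(2g-2)$. Burger and Iozzi \cite{BI} extended it to locally symmetric spaces. For compact quotients of the ball $\Bm$, $m\geq 2$, the representations attaining their bound were described by Corlette \cite{C} in rank one, by Koziarz and Maubon \cite{KM17} for the classical groups, and by Chaput and Maubon \cite{CM} for the exceptional ones.

Let now $X$ be a smooth variety of general type of dimension $m\geq2$. Its canonical model $X_\ca$ exists \cite{BCHM} and has the same fundamental group as $X$ \cite{Ta}, so that $L_\rho$ is a class on $X_\ca$. Write $K$ for the canonical divisor of $X_\ca$. Koziarz and Maubon \cite{KM10} proved the inequality
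\begin{equation}\label{KM}
|L_\rho\cdot K^{m-1}|\leq \frac{r}{m+1}\,K^m
\end{equation}
for the classical groups of rank at most two other than ${\rm SO}^\star(10)$, and showed that equality forces $X_\ca$ to be a ball quotient. Costantini and Greb \cite{CG} extended this to klt varieties, still in rank at most two, and Spinaci \cite{Spi} treated representations admitting a holomorphic equivariant map.

Inequality \eqref{KM} bounds a single linear form in $L_\rho$, and its proof depends on the semistability of the tangent bundle for the polarization $K$. Our purpose is to bound the class $L_\rho$ itself, with no choice of polarization and no restriction on $G$.

\begin{thmA}
Let $X$ be a smooth variety of general type of dimension $m\geq2$ and let $\rho:\pi_1(X)\to G$ be a representation. Then for every curve $C\subset X_\ca$,
$$
|L_\rho\cdot C|\leq\frac r2\,K\cdot C .
$$
Moreover, for $\varepsilon=\pm1$, the class $\frac r2K-\varepsilon L_\rho$ fails to be ample if and only if the universal cover of $X_\ca$ is a product $\Delta\times Y$, where $\Delta$ is the unit disc, $\pi_1(X)$ acts diagonally, and $\varepsilon L_\rho\equiv\frac r2K_\Delta$. Here $K_\Delta$ is the line bundle on $X_\ca$ induced by the canonical bundle of the first factor.
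\end{thmA}

In particular, equality on one curve is enough to split the universal cover. The constant $\frac r2$ is optimal for every $G$ and every $m$: take for $X$ a product of curves, and send the Fuchsian group of one factor diagonally into the group of a maximal polydisc of $\Y$. The theorem does not follow from the classical inequality applied to $C$, since $2g(C)-2$ is in general much larger than $K\cdot C$. When $\rho$ comes from the uniformization of the base of a fibration $X\to B$ over a curve, one recovers the nefness of $K_{X_\ca/B}$, which for surfaces goes back to Arakelov \cite{A}.

On ball quotients, it is the constant of \eqref{KM} which holds on every curve. We call a curve in a ball quotient \emph{nondegenerate} if no branch of its preimage in $\Bm$ lies in a proper totally geodesic complex submanifold.

\begin{thmB}
Let $X=\Gamma\backslash\Bm$ be a smooth compact ball quotient, $m\geq2$, and let $\rho:\Gamma\to G$ be a representation. Then for every irreducible curve $C\subset X$,
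$$
|L_\rho\cdot C|\leq\frac r{m+1}\,K\cdot C .
$$
If equality holds for one nondegenerate curve, then $L_\rho\equiv\pm\frac r{m+1}K$, so that $\rho$ is maximal.
\end{thmB}

Let $c=\frac r2$ in the setting of Theorem A, and $c=\frac r{m+1}$ in that of Theorem~B. The two inequalities say that $L_\rho=P-Q$ and $cK=P+Q$ with $P$ and $Q$ nef. Expanding powers gives the

\begin{coro}
For every subvariety $Z\subset X_\ca$ of dimension $k$, every $1\leq j\leq k$ and all nef classes $H_1,\dots,H_{k-j}$,
$$
|L_\rho^j\cdot H_1\cdots H_{k-j}\cdot Z|\leq c^j\,K^j\cdot H_1\cdots H_{k-j}\cdot Z .
$$
\end{coro}

On a ball quotient we get $|L_\rho^m|\leq(\frac r{m+1})^mK^m$. This extends to all ranks Corlette's bound \cite{C} on the volume of a representation, and it is attained by the diagonal embedding $\SU(m,1)\to\SU(rm,r)$.

As a by-product, our method also gives \eqref{KM} for every $G$. It is then natural to ask whether
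$$
|L_\rho\cdot K^{k-1}\cdot Z|\leq\frac r{k+1}\,K^k\cdot Z
$$
for all subvarieties $Z\subset X_\ca$ of dimension $k$. We obtain this for $k=1$, for $k=m$, and for all $k$ on ball quotients. We have not been able to settle the remaining cases.

\medskip

The proofs use Higgs bundles. On curves, Biquard, Garc\'ia-Prada and Rubio \cite{BGR} derive the Milnor-Wood inequality from a parabolic reduction attached to one half of the Higgs field. In higher dimension we use instead Kempf's optimal filtration \cite{Ke}, in the manner of Ramanan and Ramanathan \cite{RR}. The main point of Section~\ref{lie} is that the other half of the Higgs field preserves this filtration. In Section~\ref{higgs} we deduce a bound for the degree of $L_\rho$ in any polarization, and we study an equality case. The theorems are proved in Section~\ref{proof}. To reach curves which do not move, we turn components of an augmented base locus into log canonical centers, an idea borrowed from Takayama \cite{Ta2} and Boucksom, Broustet and Pacienza \cite{BBP}.

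\section{Optimal gradings of Hermitian Lie algebras}\label{lie}

Since $L_\rho$ depends only on the action on $\Y$, we assume from now on that $G$ is adjoint. Its complexified Lie algebra is $\fg=\fp^-\oplus\fk\oplus\fp^+$, where a central element $z$ of $\fk$ acts on the three summands by $-1,0,1$. Let $G^0$ be the centralizer of $z$ in $G_\C$. We denote by $(\,,)$ the Killing form divided by $2c_\Y$. Then the coroots of long roots have square length $2$, and ${\rm tr}(\ad x|_{\fp^+})=c_\Y(z,x)$ for $x\in\fk$. Let $x\mapsto -x^*$ be the conjugation of the compact form, and put $\langle x,y\rangle=(x,y^*)$.

An element $e\in\fp^+$ is a \emph{tripotent} if $\eta_e:=[e,e^*]$ satisfies $[\eta_e,e]=2e$. We need two standard consequences of the polydisc theorem, see \cite{Lo}.
\begin{itemize}
\item[(T1)] A tripotent satisfies $|e|^2\leq r$. If $|e|^2=r$, the eigenvalues of $\eta_e$ on $\fp^+$ belong to $\{1,2\}$.
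\item[(T2)] For every $b\in\fp^+$ there is a tripotent $e$ such that $[\eta_e,b]=2b$ and the eigenvalues of $\eta_e$ on $\fp^+$ belong to $\{1,2\}$. This holds in any semisimple Lie algebra of Hermitian type.
\end{itemize}

Let $\Lambda$ be $G^0$ or one of its Levi subgroups. A \emph{grading} is a rational multiple $u$ of the derivative of a one-parameter subgroup of $\Lambda$. We write $|u|^2=(u,u)$, and $\Lambda_u$ for the centralizer of $u$. If $V$ is a $\Lambda$-module, $V_a(u)$ is the $a$-eigenspace of $u$ and $V_{\geq a}(u)=\bigoplus_{a'\geq a}V_{a'}(u)$. A vector $v\neq0$ is \emph{unstable} if all homogeneous invariants of positive degree vanish at $v$. Equivalently, $v\in V_{\geq1}(u)$ for some $u$, and such a $u$ of minimal length is called \emph{optimal}.

\begin{quoted}[Kempf \cite{Ke}, Ramanan-Ramanathan \cite{RR}]
The optimal gradings of an unstable vector $v$ define the same parabolic subgroup of $\Lambda$, and this subgroup contains the stabilizer of $v$. They form a single orbit $u+\mathfrak n$ of its unipotent radical, hence define the same filtrations. These filtrations are defined over any field of characteristic zero over which the data are defined.

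Moreover there is a homogeneous polynomial on $V_1(u)$, of some degree $N>0$, which transforms under $\Lambda_u$ by the character $N(u,\cdot)/|u|^2$ and does not vanish at the component $\bar v$ of $v$ in $V_1(u)$.
\end{quoted}

Homogeneous polynomials of positive degree with this transformation rule will be called \emph{semi-invariants}.

\medskip

Let $\beta=(\beta_1,\dots,\beta_n)\in(\fp^+)^n$ be nonzero. It is unstable for $G^0$ because of $z$. Let $h$ be an optimal grading. After a conjugation we may assume that $h^*=h$. Let $\fl=\fl^-\oplus\fl_0\oplus\fl^+$ be the centralizer in $\fg$ of
$$
\chi=h-z .
$$
Thus $\fl_0$ is the Lie algebra of $G^0_h$, and $\fl^+=\fp^+_1(h)$. Let $\fs$ be the semisimple ideal of $\fl$ generated by $\fl^\pm$.

We say that $b\in(\fl^+)^n$ is \emph{balanced} if $\sum_i[b_i,b_i^*]=h$. Apply the Kempf-Ness theorem \cite{KN} to the subgroup of $G^0_h$ whose Lie algebra is $h^\perp$, and rescale. We see that if a semi-invariant does not vanish at a tuple, then the closure of its $G^0_h$-orbit contains a balanced tuple. This applies to $\bar\beta$. In particular $h\in\fs$, and $h$ is the grading element of $\fs$. If $b$ is balanced and if a vector $v$ in an $\fs$-module is killed by all the $b_i$, then for a Hermitian product invariant under the compact form,
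\begin{equation}\label{pos}
\langle hv,v\rangle=\sum_i|b_i^*v|^2\geq0 .
\end{equation}

A \emph{cocycle} for a tuple $b$, with values in some module, is a tuple $(\varphi_1,\dots,\varphi_n)$ such that $b_i\varphi_j=b_j\varphi_i$ for all $i,j$. For $\gamma\in(\fp^-)^n$, the elements $\beta_i+\gamma_i$ commute exactly when $\gamma$ is a cocycle for $\beta$.

\begin{lemma}\label{cocycle}
Every cocycle $\gamma\in(\fp^-)^n$ for $\beta$ has its components in $\fg_{\geq0}(\chi)$.
\end{lemma}

\begin{proof}
Let $-w$ be the lowest eigenvalue of $h$ occurring in $\gamma\neq0$. We must show that $w\leq1$, so assume $w>1$. The lowest component of $\gamma$ is a cocycle for $\bar\beta$. Having a nonzero cocycle in $\fp^-_{-w}(h)$ is a closed $G^0_h$-invariant condition. Hence some balanced $b$ has such a cocycle $\varphi$.

The eigenspace $\fg_{1-w}(\chi)$ is an $\fs$-module on which $h$ has eigenvalues among $-w,1-w,2-w$. After a projection, $\varphi$ takes its values in the lowest eigenspace $U_{-w}$ of an irreducible submodule $U$. Call \emph{length} of an irreducible $\fs$-module the difference between the extreme eigenvalues of $h$. Since $h$ has trace zero and $w>1$, the length of $U$ is $2$, and the spectrum of $h$ on $U$ is not symmetric about $0$. The length is additive in the highest weight, and it is a positive integer for fundamental modules. So $U$ embeds in a product $U'\otimes U''$ of two modules of length one, or $U$ is fundamental.

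Assume that $U\subset U'\otimes U''$. The $\varphi_j$ lie in the product of the lowest eigenspaces, so $(b_i\otimes1)\varphi_j$ and $(1\otimes b_i)\varphi_j$ are separately symmetric in $i,j$. Hence $(b_i\otimes b_k)\varphi_j$ is symmetric in $i,j,k$, and $v_{ij}=(b_i\otimes1-1\otimes b_i)\varphi_j$ satisfies
$$
b_kv_{ij}=(b_i\otimes b_k-b_k\otimes b_i)\varphi_j=0 .
$$
Its weight is $1-w<0$, so $v_{ij}=0$ by \eqref{pos}. The two terms of $v_{ij}$ lie in complementary subspaces, so $b_i\varphi_j=0$. Then $\varphi=0$ by \eqref{pos} again, a contradiction.

Otherwise $U$ is a fundamental module of a simple factor of $\fs$, and we replace $\fs$, $b$ and $h$ by their components in this factor. Since the spectrum is not symmetric, $U$ is not self-dual and $\fs$ is not of tube type. So $\fs$ is of type $\mathfrak{su}(p,q)$, $\mathfrak{so}^\star(2k)$ with $k\geq5$ odd, or $\mathfrak e_6$. The lengths of the relevant modules are as follows:
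\begin{itemize}
\item[--] $\min(a,p+q-a,p,q)$ for $\Lambda^a\C^{p+q}$;
\item[--] $(k-1)/2$ for the half-spin modules of $\mathfrak{so}_{2k}$;
\item[--] $2$ for the $27$-dimensional modules of $\mathfrak e_6$, and $3$ for its two other fundamental modules which are not self-dual.
\end{itemize}
The module $\Lambda^2\C^{p+q}$ and its dual have already been excluded, and two cases remain.

\smallskip
\emph{$U$ is a half-spin module of $\mathfrak{so}_{10}$ or a $27$-dimensional module of $\mathfrak e_6$.} The eigenspaces of $h$ have dimensions $1,10,5$ or $1,16,10$, and $w>1$ means that $U_{-w}$ is the line. Write $\varphi_j=a_jv$. The map $x\mapsto xv$ is injective on $\fs\cap\fp^+$, which is irreducible under $\fs\cap\fk$. So $a_jb_i=a_ib_j$, the $b_i$ are proportional, and $h=[x,x^*]$ for a single $x\in\fs\cap\fp^+$. Then $2h$ belongs to an $\mathfrak{sl}_2$-triple and its spectrum is symmetric, a contradiction.

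\smallskip
\emph{$U=\Lambda^a(W\oplus V)$, with $\fs\cap\fp^+={\rm Hom}(W,V)$, $\dim W=2$ and $\dim V=p$.} Here $U_{-w}\simeq\Lambda^{a-2}V$ and $w=2-\frac{2a}{p+2}$, so that $p>2a-2$. For $x\in W$, the element $\psi_{ij}(x)=b_i(x)\wedge\varphi_j$ of $\Lambda^{a-1}V$ is symmetric in $i,j$. By \eqref{pos}, some $\psi_{ij}(x)$ is nonzero for general $x$. Now $b_k(x)\wedge\psi_{ij}(x)$ is symmetric in $i,j$ and skew in $k,i$, hence zero. Thus for general $x$ the vectors $b_k(x)$ span a space of dimension at most $a-1$, and $\dim\sum_kb_k(W)\leq2a-2<p$. This is impossible, because $h|_V=\sum_kb_kb_k^*$ is a nonzero scalar.
\end{proof}

\begin{lemma}\label{degree}
Let $F$ be a nonzero semi-invariant of degree $N$ on $(\fl^+)^n$, homogeneous of degree $\lambda_1$ in the first variable. Then $|h|^2(N+\lambda_1)\leq rN$.
\end{lemma}

\begin{proof}
Choose $b$ with $F(b)\neq0$, and let $e\in\fl^+$ be given by (T2), applied to $b_1$ in $\fs$. We have $(h,\eta_e)=([h,e],e^*)=|e|^2\leq r$. As $t\to0$,
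$$
t^{N(h,\eta_e)/|h|^2}F(b)=F(t^{\eta_e}b)=O\big(t^{2\lambda_1+(N-\lambda_1)}\big),
$$
and the lemma follows.
\end{proof}

The last lemma of this section is only needed for the rigidity statement in Theorem~B.

\begin{lemma}\label{extreme}
Assume that $n\geq2$, that $|h|^2=\frac{rn}{n+1}$, and that some $\SL_n$-invariant semi-invariant does not vanish at $\bar\beta$. Then $\beta$ has no nonzero cocycle in $\fp^-$.
\end{lemma}

\begin{proof}
By the Kempf-Ness theorem, the closure of the $(G^0\times\GL_n)$-orbit of $\beta$ contains a balanced tuple $b$ whose Gram matrix is scalar. It is enough to prove the lemma for $b$. Since $\sum|b_i|^2=|h|^2$, we have $|b_i|^2=\frac r{n+1}$. With $e$ as in the previous proof,
$$
r\geq(h,\eta_e)=\sum_i\langle[\eta_e,b_i],b_i\rangle\geq2|b_1|^2+\sum_{i>1}|b_i|^2=r .
$$
So for $i>1$, $b_i$ has weight $1$ for $\eta_e$. Then $[[b_1,b_i^*],b_1]$ has weight $3$ and vanishes.

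This holds in every unitary basis of $\C^n$. Writing $b(\xi)=\sum\xi_ib_i$, we find that $[[b(\xi),b(\zeta)^*],b(\xi)]$, as a polynomial in $\xi$ and $\bar\zeta$, is divisible by the irreducible polynomial $\sum\xi_i\bar\zeta_i$. Hence $[[b_i,b_j^*],b_k]=\delta_{ij}\ell_k+\delta_{jk}\ell_i$ for some $\ell_k$, and summing over $i=j$ gives $b_k=(n+1)\ell_k$. With $e_i=\sqrt{n+1}\,b_i$ and $E_{ij}=[e_i,e_j^*]$, we get
$$
[E_{ij},e_k]=\delta_{ij}e_k+\delta_{jk}e_i,\qquad [E_{12},E_{21}]=E_{11}-E_{22}.
$$
The $e_i$ are tripotents with $|e_i|^2=r$. By (T1), the weights of $(E_{11},E_{22})$ on $\fp^-$ lie in $\{-1,-2\}^2$.

Let $\varphi$ be a cocycle. Bracketing $[e_1,\varphi_2]=[e_2,\varphi_1]$ with $e_1^*$ and $e_2^*$ gives $E_{11}\varphi_2=E_{21}\varphi_1$ and $E_{12}\varphi_2=E_{22}\varphi_1$. Since $E_{21}$ has weight $(-1,1)$, the vectors $\varphi_2$ and $\varphi_1$ have weights $(-2,-1)$ and $(-1,-2)$. Then $4\varphi_2=E_{21}E_{12}\varphi_2=\varphi_2$, so $\varphi_2=0$. The same argument applies to every index.
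\end{proof}

\section{The Toledo class: arbitrary polarizations}\label{higgs}

Let $Z$ be a smooth projective variety of dimension $d\geq1$. Degrees and slopes are computed with respect to a product $\alpha$ of $d-1$ nef real classes. Harder-Narasimhan filtrations exist in this setting and are compatible with tensor products \cite{GKP}. For a torsion free sheaf $A$ of rank $n$, let $\mu_1(A)\geq\dots\geq\mu_n(A)$ be the slopes of this filtration, repeated according to rank, and set
$$
\nu(A)=\max_{0\leq j\leq n}\frac{\mu_1(A)+\dots+\mu_j(A)}{j+1}.
$$

Every representation $\rho:\pi_1(Z)\to G$ can be deformed to a reductive one, and this does not change $L_\rho$. Assume that $\rho$ is reductive. By Corlette \cite{C} and Simpson \cite{S2}, there is an equivariant pluriharmonic map $f$. It gives a holomorphic principal $G^0$-bundle $P$, with $P(\fp^+)\simeq f^\star T_\Y$ as smooth bundles, and a Higgs field in $H^0(\Omega^1_Z\otimes P(\fp^+\oplus\fp^-))$. In particular $L_\rho$ is of type $(1,1)$. The map $f$ is holomorphic if and only if the $\fp^-$ part of the Higgs field vanishes. Subsheaves of $P(\fg)$ invariant under the Higgs field have nonpositive degree. For our $\alpha$, this follows by restricting to complete intersection curves and passing to the limit.

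A \emph{lift} of the Higgs field consists of a vector bundle $A$, a morphism $A\to\Omega^1_Z$, and a section
$$
\theta=\beta+\gamma\in H^0\big(A\otimes P(\fp^+\oplus\fp^-)\big),\qquad[\theta\wedge\theta]=0,
$$
which is mapped to the Higgs field. For instance, if the Higgs bundle is pulled back by a morphism $g:Z\to X$, one may take $A=g^\star\Omega^1_X$.

Let $u$ be a grading, and suppose that $P$ is reduced to the parabolic subgroup of $u$ at the generic point of $Z$. The reduction extends outside codimension $2$, and we ignore subsets of codimension $2$ from now on. It filters every associated bundle, and the graded pieces are associated to a $G^0_u$-bundle $P_u$. Let $\deg u$ be the degree of the $\Q$-line bundle associated to $P_u$ by the character $(u,\cdot)$. For example, $\deg z=-L_\rho\cdot\alpha$. The number $2c_\Y\deg u=\sum_aa\deg{\rm gr}_aP(\fg)$ is a nonnegative combination of the degrees of the subsheaves $P(\fg)_{\geq a}$. Therefore
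\begin{equation}\label{ss}
\deg u\leq0\quad\mbox{if $\theta$ takes its values in $\fg_{\geq0}(u)$.}
\end{equation}

Lower bounds for $\deg u$ come from the argument of \cite{RR}. Let $V$ be a $G^0$-module, $B$ a torsion free sheaf of rank $n$, and $s$ a nonzero section of $B\otimes P(V)$ whose general value in $V^n$ is unstable. Its optimal grading $u$ gives a reduction as above, and $s$ induces a section $\bar s$ of $B\otimes P_u(V_1(u))$. The semi-invariants of degree $N$ form a $\GL_n$-module, whose dual is a sum of Schur modules $S_\lambda\C^n$, $\lambda$ being a partition of $N$. Evaluating them on $\bar s$, we get for some $N$ and some such $\lambda$ a nonzero section of $S_\lambda B\otimes\mathcal L$. Here $\mathcal L$ is the line bundle given by the character $N(u,\cdot)/|u|^2$. The largest slope of $S_\lambda B$ is $\sum\lambda_i\mu_i(B)$, so that
\begin{equation}\label{rr}
-\deg u\leq\frac{|u|^2}N\sum_i\lambda_i\,\mu_i(B).
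\end{equation}
The same holds for principal bundles whose group is a Levi subgroup of $G^0$.

\begin{prop}\label{master}
For every lift of the Higgs field, $|L_\rho\cdot\alpha|\leq r\,\nu(A)$.
\end{prop}

\begin{proof}
Exchanging $\fp^+$ and $\fp^-$ changes the sign of $L_\rho$, so it suffices to prove the upper bound. If $\beta=0$, then \eqref{ss} with $u=-z$ gives $L_\rho\cdot\alpha\leq0$.

Otherwise let $h$ be the optimal grading of $\beta$, and $\chi=h-z$. The field $\beta$ takes its values in $\fg_{\geq0}(\chi)$ by definition, and so does $\gamma$ by Lemma~\ref{cocycle}. Hence $\deg\chi\leq0$. Apply \eqref{rr} to $\beta$, writing $\mu_i=\mu_i(A)$ and $\lambda_{n+1}=0$:
\begin{equation}\label{chain}
\begin{aligned}
L_\rho\cdot\alpha=\deg\chi-\deg h\leq-\deg h
&\leq\frac{|h|^2}N\sum_{j=1}^n(\lambda_j-\lambda_{j+1})(\mu_1+\dots+\mu_j)\\
&\leq\frac{|h|^2}N\,(N+\lambda_1)\,\nu(A)\leq r\,\nu(A).
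\end{aligned}
\end{equation}
The last step is Lemma~\ref{degree}. It applies because $\lambda$ is a weight of $S_\lambda\C^n$, so that there is a nonzero semi-invariant of multidegree $\lambda$.
\end{proof}

On a resolution of $X_\ca$, the cotangent bundle is semistable for $\alpha=K^{m-1}$ by Enoki's theorem \cite{En}. Then $\nu(\Omega^1)=K^m/(m+1)$, and we obtain \eqref{KM} for every $G$. For Theorem~A we need to understand the opposite situation, where a single direction carries the whole degree.

\begin{prop}\label{rankone}
Assume that $\mu_1(A)>0=\mu_2(A)=\dots=\mu_n(A)$ and that $L_\rho\cdot\alpha=\frac r2\mu_1(A)$. Let $A_1\subset A$ be the maximal destabilizing subsheaf, which has rank one. Then $\theta$ is a section of $A_1\otimes P(\fp^+\oplus\fp^-)$.
\end{prop}

\begin{proof}
All the inequalities in \eqref{chain} are equalities. Hence
$$
\lambda=(N,0,\dots,0),\qquad|h|^2=\frac r2,\qquad\deg\chi=0,\qquad\deg\mathcal L=-N\mu_1 .
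$$
The nonzero section of $S^NA\otimes\mathcal L$ is of the form $\xi\mapsto\Phi(\bar\beta(\xi))$, $\xi\in A^\vee$, for a semi-invariant $\Phi$ on $\fl^+$.

If $\Phi(x)\neq0$, the closure of the $G^0_h$-orbit of $x$ contains a balanced element, hence a tripotent $e$ with $\eta_e=2h$. Since $|e|^2=2|h|^2=r$, the eigenvalues of $h$ on $\fp^+$ lie in $\{\frac12,1\}$, and $\beta=\bar\beta$. Moreover $[\fl_0,e]=\fl^+$ by $\mathfrak{sl}_2$-theory, so the orbit of $e$ is open and contains $x$. Thus there is a unique $x^{-1}\in\fl^-$ such that $(x,2h,x^{-1})$ is an $\mathfrak{sl}_2$-triple. The map $x\mapsto x^{-1}$ is equivariant and regular on $\{\Phi\neq0\}$. For some $a\geq1$, the map $x\mapsto\Phi(x)^ax^{-1}$ is therefore polynomial, of degree $aN-1$.

Let $T_0\subset A^\vee$ be the annihilator of $A_1$. The formula
$$
s(\xi,\zeta)=\Phi(\beta(\xi))^a\,[\beta(\zeta),\beta(\xi)^{-1}],\qquad\xi\in A^\vee,\ \zeta\in T_0,
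$$
defines a section of $B\otimes P_h(\fl_0)$, where $B=S^{aN-1}A\otimes(A/A_1)\otimes\mathcal L^a$. The largest slope of $B$ is $-\mu_1<0$. Suppose that $s\neq0$. Positive tensor powers of $B$ have no nonzero sections, so the general value of $s$ is unstable for $G^0_h$. By \eqref{rr}, its optimal grading $u$ satisfies $\deg u>0$.

Let $\bar\gamma$ be the component of $\gamma$ in $\fl^-$. We claim that $\beta$ and $\bar\gamma$ take their values in $\fl_{\geq0}(u)$. We work at a general point of $Z$. Choose a basis $(\xi_i)$ of $A^\vee$ with $\xi_k\in T_0$ for $k\geq2$ and $\Phi(\beta_1)\neq0$, where $\beta_i=\beta(\xi_i)$. Put $b=\beta_1$. Under the triple $(b,2h,b^{-1})$, the algebra $\fl$ is a sum of trivial and adjoint modules. So $\fl_0=\fd\oplus\fm$, where $\fd$ is the centralizer of the triple and $\fm=[b,\fl^-]=[\fl^+,b^{-1}]$. The Weyl element of the triple induces an involution $\sigma$ of $G_h^0$ which is $1$ on $\fd$ and $-1$ on $\fm$. In particular $[\fm,\fm]\subset\fd$.

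Consider the elements $t_k=[\beta_k,b^{-1}]$, $k\geq2$, and $t=[b,\bar\gamma_1]$ of $\fm$. We have
$$
2\beta_k=[t_k,b],\qquad 2\bar\gamma_1=[b^{-1},t].
$$
The relation $[b,\bar\gamma_k]=[\beta_k,\bar\gamma_1]$ becomes $2[b,\bar\gamma_k]=[t_k,t]-[b,[t_k,\bar\gamma_1]]$. Its components in $\fd$ and $\fm$ give
$$
[t_k,t]=0,\qquad2\bar\gamma_k=-[t_k,\bar\gamma_1].
$$

The tuple $(t_k)$ is nonzero since $s\neq0$. It is unstable since the $t_k$ are multiples of values of $s$. Its optimal gradings form an affine space, which is preserved by $\sigma$ because $\sigma t_k=-t_k$. So one of them, $u'$, lies in $\fd$. Then $b$ and $b^{-1}$ have weight $0$ for $u'$, and $\beta_k\in\fl_{\geq1}(u')$. As $t$ commutes with the $t_k$, it lies in the parabolic subalgebra of $u'$. The formulas above now show that all the $\bar\gamma_i$ lie in $\fl_{\geq0}(u')$.

For general $\xi$, the element $\tau^{u'}\beta(\xi)$ tends to a nonzero multiple of $b$ as $\tau\to0$. So $\tau^{u'}\beta(\xi)^{-1}$ has a limit, that is, $\beta(\xi)^{-1}\in\fl_{\geq0}(u')$. Hence $s$ takes its values in $\fl_{\geq1}(u')$, and $u'$ is also optimal for $s$. The gradings $u$ and $u'$ define the same filtration, which proves the claim.

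The other components of $\gamma$ have positive weight for $\chi$. Refining the reduction by $u$, we see that $\theta$ takes its values in $\fg_{\geq0}(\chi+\delta u)$ for small rational $\delta>0$. But $\deg(\chi+\delta u)=\delta\deg u>0$, which contradicts \eqref{ss}.

Therefore $s=0$. With the same notation, $t_k=0$ and $\beta_k=0$ for $k\geq2$. Finally $[b,\gamma_k]=[\beta_k,\gamma_1]=0$. Since $2h$ has negative eigenvalues on $\fp^-$, $\ad b$ is injective there, and $\gamma_k=0$.
\end{proof}

\section{Proofs of the main results}\label{proof}

If $X$ is a projective klt variety, its singularities are rational, so $H^2(X,\mathcal O_X)$ does not change under resolution. Hence $L_\rho$ is the class of a $\Q$-line bundle on $X$. We prove the inequality of Theorem~A in the following form, which covers minimal varieties of any Kodaira dimension.

\begin{theo}\label{nef}
Let $X$ be a projective klt variety with $K_X$ nef, and let $\rho:\pi_1(X)\to G$ be a representation. Then $\frac r2K_X+L_\rho$ and $\frac r2K_X-L_\rho$ are nef.
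\end{theo}

We then turn to the equality case of Theorem~A, and finally to ball quotients.

\subsection{The inequality on every curve}

We use three known results. The first is Nakamaye's theorem for real divisors on singular varieties.

\begin{quoted}[Birkar \cite{Bi}]
Let $M$ be a nef $\R$-Cartier divisor on a projective variety. Every irreducible component $Z$ of the augmented base locus $\mathbf B_+(M)$ has positive dimension and satisfies $M^{\dim Z}\cdot Z=0$.
\end{quoted}

\begin{quoted}[Fujino-Hashizume {\cite[Theorem 1.2]{FH}}]
Let $D\geq0$ be a divisor on a normal projective variety $X$ with $K_X+D$ $\R$-Cartier, and let $Z$ be a log canonical center of $(X,D)$. On the normalization $Z^n$ of $Z$, the divisor $(K_X+D)|_{Z^n}-K_{Z^n}$ is the sum of an effective divisor and of the birational push-forward of a nef divisor.
\end{quoted}

Here $(X,D)$ only has to be log canonical at the generic point of $Z$. The third result is the bend and break lemma for foliations, in the form given in \cite[Section 2]{Sp}.

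\begin{quoted}[Miyaoka, Shepherd-Barron]
Let $\mathcal G$ be a foliation on a normal projective variety of dimension $d$. Let $D_1,\dots,D_d$ be nef $\R$-divisors with $D_1\cdots D_d=0$ and $K_{\mathcal G}\cdot D_2\cdots D_d<0$. Then through a general point there is a rational curve $R$ with $D_1\cdot R=0$.
\end{quoted}

\begin{prop}\label{threshold}
Let $X$ be a projective klt variety, $\rho:\pi_1(X)\to G$ a reductive representation, and $H$ an ample $\Q$-divisor such that $H-K_X$ is nef. Assume that $M=H-tL_\rho$ is nef but not ample for some $0<t\leq\frac2r$. Then $t=\frac2r$, the class $M$ is not big, and on a resolution $X'$ of $X$ the Higgs field $T_{X'}\to P(\fg)$ has generic rank one.
\end{prop}

\begin{proof}
Let $Z$ be an irreducible component of $\mathbf B_+(M)$, of dimension $d$. Note that $Z=X$ if and only if $M$ is not big. Let $i$ be the largest integer such that $M^i\cdot H^{d-i}\cdot Z>0$. By Birkar's theorem, $i<d$. On a resolution $Z'$ of $Z$, we use the polarization $\alpha=M^i\cdot H^{d-1-i}$. It satisfies
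$$
M\cdot\alpha=0,\qquad H'\cdot\alpha>0\ \mbox{ for every ample class $H'$ on $X$.}
$$

We first show that
\begin{equation}\label{adj}
K_{Z'}\cdot\alpha\leq H\cdot\alpha,\quad\mbox{with strict inequality if }Z\neq X.
\end{equation}
Exceptional divisors have degree zero, so this is clear when $Z=X$. Otherwise, choose an ample real class $H'$ such that $M-H'$ is a $\Q$-divisor with stable base locus $\mathbf B_+(M)$, and consider the linear system of a sufficiently divisible multiple of it. Let $c$ be the log canonical threshold of its base ideal at the generic point of $Z$. It is positive because $X$ is klt. Let $D$ be $c$ times the average of many general members of the system. Since $Z$ is a component of the base locus, it is a log canonical center of $(X,D)$. Moreover $D\equiv s(M-H')$ with $s>0$. By the theorem of Fujino and Hashizume,
$$
K_{Z'}\cdot\alpha\leq(K_X+D)\cdot\alpha=K_X\cdot\alpha-sH'\cdot\alpha<H\cdot\alpha .
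$$

Next, the slopes $\mu_j$ of $\Omega^1_{Z'}$ are nonnegative. Indeed, suppose that the maximal destabilizing subsheaf $\mathcal G$ of $T_{Z'}$ has positive slope. The bracket $\Lambda^2\mathcal G\to T_{Z'}/\mathcal G$ then vanishes by comparison of slopes, so $\mathcal G$ is a foliation with $K_{\mathcal G}\cdot\alpha<0$. Through a general point of $Z'$ we find a rational curve $R$ with $M\cdot R=0$. Since $\mathbb P^1$ is simply connected, $L_\rho\cdot R=0$. Hence $H\cdot R=0$, which is absurd.

It follows that $\nu(\Omega^1_{Z'})\leq\frac12K_{Z'}\cdot\alpha$. Apply Proposition~\ref{master} on $Z'$, after deforming the induced representation to a reductive one if necessary. With \eqref{adj}, we get
$$
0<H\cdot\alpha=t\,L_\rho\cdot\alpha\leq tr\,\nu(\Omega^1_{Z'})\leq\frac{tr}2\,K_{Z'}\cdot\alpha\leq\frac{tr}2\,H\cdot\alpha .
$$
Thus $t=\frac2r$ and all these inequalities are equalities. In particular $Z=X$, $\mu_1=K_{Z'}\cdot\alpha>0$, $\mu_j=0$ for $j\geq2$, and $L_\rho\cdot\alpha=\frac r2\mu_1$. Proposition~\ref{rankone} gives the last assertion.
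\end{proof}

\begin{proof}[Proof of Theorem~\ref{nef}]
We may assume that $\rho$ is reductive. Let $H=K_X+\delta H_0$, with $H_0$ ample and $\delta>0$ rational. By Proposition~\ref{threshold}, the class $H-tL_\rho$ stays ample for $0\leq t<\frac2r$. Letting $t\to\frac2r$ and $\delta\to0$ shows that $\frac r2K_X-L_\rho$ is nef. For the other sign, reverse the complex structure of $\Y$.
\end{proof}

\subsection{The equality case}

We now complete the proof of Theorem~A. We may assume that $\varepsilon=1$ and that $\rho$ is reductive, and we put $L=\frac2rL_\rho$. We need the following refinement of Enoki's theorem.

\begin{quoted}[Guenancia \cite{Gu}]
The tangent sheaf of $X_\ca$ is polystable with respect to $K$.
\end{quoted}

Suppose first that the universal cover splits as in the statement. Then $K_\Delta$ is a direct summand of the reflexive cotangent sheaf, so $K_\Delta\cdot K^{m-1}=K^m/m$. Since $K_\Delta^2=0$, we get $(K-L)^m=0$, and $K-L$ is not ample.

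Suppose conversely that $K-L$ is not ample. By Proposition~\ref{threshold} with $H=K$, we have $(K-L)^m=0$, and the Higgs field $\theta$ has rank one on a resolution $X'$ of $X_\ca$. The class $L$ is represented by a constant multiple of the $(1,1)$-form $(z,[\theta,\theta^*])$, which has rank at most one. So $L^2=0$, and therefore
\begin{equation}\label{slope}
L\cdot K^{m-1}=K^m/m .
\end{equation}

After further blow-ups, $\theta$ factors through a line subbundle $\cN^{-1}$ of $P(\fp^+\oplus\fp^-)$. This gives a nonzero morphism $\cN\to\Omega^1_{X'}$ and a lift of the Higgs field with $A=\cN$. The subbundle $\cN^{-1}$ is killed by $\ad\theta$, so it has nonpositive degree on every curve, as in Zuo \cite{Z}. Thus $\cN$ is nef. Proposition~\ref{master}, applied on the normalization of each curve of $X'$ with $A=\cN$, now shows that $D=c_1(\cN)-L$ is nef.

On the other hand, semistability and \eqref{slope} give $D\cdot K^{m-1}\leq0$. On $X'$, write $K$ as the sum of an ample class $H_0$ and of an effective class. Replacing the factors $K$ by $H_0$ one at a time, we find $D\cdot H_0^{m-1}\leq0$. Since $D$ is nef, $D\equiv0$, that is, $\cN\equiv L$.

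Consider the system of Hodge bundles $\cN\oplus\mathcal O_{X'}$ defined by $\cN\to\Omega^1_{X'}$. It is stable for $H_0$, because its only saturated invariant subsheaf of rank one is $\mathcal O_{X'}$ and $\cN\cdot H_0^{m-1}>0$. Its discriminant $c_1(\cN)^2\cdot H_0^{m-2}$ vanishes. By Simpson's theorem \cite[Theorem 1, Proposition 3.4 and Section 8]{S1}, such a system comes from a projectively flat variation of Hodge structure. Its period map is a holomorphic map $g:\widetilde{X'}\to\Delta$, equivariant for a representation in ${\rm Aut}(\Delta)$, such that $g^\star\Omega^1_\Delta\to\Omega^1_{X'}$ is identified with $\cN\to\Omega^1_{X'}$. The fibers of $\widetilde{X'}\to\widetilde X_\ca$ are compact and connected by \cite{Ta}, and $\widetilde X_\ca$ is normal. So $g$ descends to a map $g:\widetilde X_\ca\to\Delta$.

By \eqref{slope}, the subsheaf $g^\star\Omega^1_\Delta$ of the reflexive cotangent sheaf of $X_\ca$ has maximal slope. By polystability it is a direct summand. Dually, $dg$ has a $\pi_1$-equivariant right inverse $g^\star T_\Delta\to T_{\widetilde X_\ca}$. Hence the coordinate vector field of $\Delta$ lifts to a holomorphic vector field on the complex space $\widetilde X_\ca$, which has a local flow. By equivariance and compactness of $X_\ca$, there is $\delta>0$ such that the integral curve through any point $x$ is defined over the hyperbolic disc of radius $\delta$ around $g(x)$. Since $\Delta$ is simply connected, every integral curve is a section of $g$ over all of $\Delta$.

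The flow thus gives an isomorphism $\Delta\times g^{-1}(0)\simeq\widetilde X_\ca$. The fundamental group permutes the fibers of $g$ and the integral curves, so it acts diagonally. Finally $L\equiv\cN=K_\Delta$, which proves Theorem~A.\qed

\subsection{Ball quotients}

We prove Theorem~B. We may assume that $\rho$ is reductive and, after a finite \'etale cover, that $\Gamma$ lifts to $\SU(m,1)$. Let $\kappa$ be the line bundle on $X$ induced by the tautological bundle of $\Bm\subset\mathbb P^m$, so that $K=(m+1)\kappa$. Let $E$ be the flat bundle of the standard representation. The Higgs bundle of $E^\vee$ is $(\Omega^1_X\oplus\mathcal O_X)\otimes\kappa^{-1}$, and its Higgs field maps the first summand to the second.

Let $g:\hat C\to X$ be the normalization of $C$, and let $A=g^\star\Omega^1_X$. For a subbundle $F\subset A$ of rank $j$, the bundle $(F\oplus\mathcal O)\otimes\kappa^{-1}$ is a Higgs subbundle of $g^\star E^\vee$. Hence
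\begin{equation}\label{ball}
\deg F\leq(j+1)\,\kappa\cdot C .
\end{equation}
So $\nu(A)=\kappa\cdot C$, and Proposition~\ref{master} gives the inequality of Theorem~B.

Assume now that $C$ is nondegenerate and, up to reversing the complex structure of $\Y$, that $L_\rho\cdot C=r\,\kappa\cdot C$. If \eqref{ball} is an equality, the corresponding Higgs subbundle is a flat orthogonal summand. Dually, $g^\star E$ has a flat subbundle of rank $j+1$ containing the tautological line. By nondegeneracy, $j=m$. Therefore $\mu_1(A)+\dots+\mu_j(A)<(j+1)\nu(A)$ for all $j<m$. Equality in \eqref{chain} then forces $\lambda_1=\dots=\lambda_m$ and $|h|^2=\frac{rm}{m+1}$.

By Lemma~\ref{extreme}, $\beta$ has no nonzero cocycle in $\fp^-$ at a general point of $C$. This is an open condition on $X$. So $\gamma$ vanishes on an open subset of $X$, hence everywhere, and the equivariant map $f:\Bm\to\Y$ is holomorphic.

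Let $\omega$ be the K\"ahler form of $\Bm$ with holomorphic sectional curvature $-1$, and let $\psi=r\omega-f^\star\omega_\Y$. The Ahlfors-Schwarz lemma on complex geodesics shows that $\psi\geq0$. By its equality case \cite{He}, if $\psi$ vanishes on a complex tangent line, then it vanishes on the whole complex geodesic tangent to that line. Since $\int_C\psi=0$, the restriction of $\psi$ to $C$ is zero.

Recall that the totally geodesic complex submanifolds of $\Bm\subset\C^m$ are its affine sections. Among the connected locally closed complex submanifolds $S\subset\Bm$ which lie in no affine hyperplane and satisfy $\psi|_S=0$, choose one of maximal dimension. Such submanifolds exist because $C$ is nondegenerate. Let
$$
\mathcal U=\{(y,v)\in T_S:\ y+v\in\Bm\},\qquad\phi(y,v)=y+v .
$$
The map $\phi$ sends the radial vector field of $T_S$ to vectors which are tangent to complex geodesics tangent to $S$. These vectors lie in the kernel of the semipositive form $\psi$. As $\phi^\star\psi$ is closed, it is invariant under $(y,v)\mapsto(y,tv)$ for $0<t\leq1$. Letting $t\to0$, we obtain $\phi^\star\psi=0$.

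Near a point of maximal rank, the image of $\phi$ is a submanifold on which $\psi$ vanishes. It lies in no hyperplane, since $\mathcal U$ is connected and $\phi(\mathcal U)\supset S$. By maximality, $\phi$ has rank $\dim S$ everywhere, which means that the Euclidean second fundamental form of $S$ is zero. So $S$ is open in an affine subspace, hence in $\Bm$. By real analyticity $\psi=0$, and $L_\rho\equiv r\kappa$.\qed

\end{document}
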